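\documentclass[aps,prl,twocolumn,floatfix]{revtex4}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Nearly non-contextual observers nearly obey Born's rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the many-worlds interpretation Born's rule follows from Gleason's
theorem if the observer's probabilities are exactly non-contextual.
Here I prove an inequality that covers arbitrary probability
assignments. If a change of context never shifts the probability of an
event by more than $\epsilon$, then a single quantum state reproduces
all probabilities to within $K\epsilon$, where $K$ is a universal
constant, independent of the dimension. This holds for ideal
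measurements in all dimensions above two, and for general measurements
in all dimensions, even if distinct experiences are not exactly
orthogonal. The linear dependence on $\epsilon$ is optimal. The proof
extends the Kalton--Roberts theorem on nearly additive set functions to
von Neumann algebras.
\end{abstract}

\maketitle

If unitary quantum physics applies to everything, observers included
\cite{Everett}, then one would like to know why their experiences
follow the Born rule. Simon \cite{Simon} proposed to start from the
orthogonality of states that correspond to distinct conscious
experiences. Unitarity then associates each ideal measurement with a
basis, and Gleason's theorem \cite{Gleason} supplies the probabilities.
As he pointed out, the last step needs a further premise, namely that
the probability of an outcome is independent of the rest of the basis.
Exact independence is a strong demand. Different bases are measured with
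different devices and lead to different brain states, and no observer
could establish that two probabilities are precisely equal. Moreover,
the relevant dimensions can be enormous, so one may worry that tiny
discrepancies between contexts could add up to a completely different
probability law. In this note I show that they cannot. For any
probability law, the distance from the Born rule and the amount of
contextuality agree up to universal constant factors.

Gleason's theorem has been extended to general measurements
\cite{Busch} and to von Neumann algebras \cite{CY,BW}, with exact
additivity as the hypothesis. Other derivations rely on exact principles
of rationality or symmetry \cite{DWZ}, on conservation of probability
within uncoupled sets of worlds \cite{Short}, or on refinement or metric
conditions \cite{LelaLax}. The status of such premises is still debated
\cite{debate}. On the quantitative side, it is known that in a fixed
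dimension finitely many exact constraints enforce Gleason's conclusion
approximately \cite{HP}, and deviations from the Born rule have been
related to signaling for the special laws $p_i\propto|\alpha_i|^r$
\cite{BBJ}. The closest result to the present one is classical. Kalton
and Roberts \cite{KR} showed that a nearly additive function on an
algebra of sets is near an additive one, with a universal constant (see
Ref.~\cite{HoKania} for a recent improvement of its value). I am not
aware of an earlier quantum version of their theorem. It is the main
thing to be proved below.

Consider an observer, Alice, and a fixed preparation of a system, which
may be entangled with other systems. In an experiment $X$ she couples to
it through a unitary $U$, starting from a state $|O_0\rangle$ that
includes her apparatus and surroundings. Her finitely many possible
results correspond to orthogonal projections $\Pi_i$ that sum to the
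identity. This defines operators on the system,
\begin{equation}
E_i=\langle O_0|U^\dagger\Pi_iU|O_0\rangle,\qquad \sum_iE_i=1 .
\end{equation}
They are effects, i.e.\ $0\le E_i\le1$. For an ideal measurement they
are projections. If distinct experiences are only approximately
orthogonal, one can let the $\Pi_i$ be positive operators
\cite{Page}, and the $E_i$ are still effects. Results with $E_i=0$,
which are absent from the final state for every input, are omitted. An
event $A$ is a set of results, and its operator is
$E_X(A)=\sum_{i\in A}E_i$. So far these operators only describe the
dynamics. Now let Alice assign to each experiment an {\it arbitrary}
probability distribution $p_X$. It need not be continuous or measurable
as a function of $X$, and it may depend on every detail of the
apparatus.

Let the $E_i$ belong to a von Neumann algebra $\M$. The reader may think
of all operators on a space of dimension $d$. I consider two cases. In
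the {\it general} case $\E$ denotes the set of all effects in $\M$. In
the {\it ideal} case $\E$ denotes the set of projections, and $\M$ is
required to have no direct summand of type $\mathrm{I}_2$. For the
algebra of all operators this just excludes $d=2$, where Gleason's
theorem fails. In both cases I suppose that the operators of Alice's
events lie in $\E$, and that any $E,E'\in\E$ with $E+E'\le1$ are the
operators of two disjoint events in some experiment. One ideal
measurement for each basis of a finite-dimensional space, as in
Ref.~\cite{Simon}, is an example.

The contextuality of her assignment is
\begin{equation}
\epsilon=\sup_{E_X(A)=E_Y(A')}|p_X(A)-p_Y(A')| ,
\label{eps}
\end{equation}
and its distance from the Born rule is
\begin{equation}
\Delta=\min_\omega\,\sup_{X,A}\,|p_X(A)-\omega(E_X(A))| .
\end{equation}
Here $\omega$ runs over the states of $\M$, which in finite dimension
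are the functionals $\tr(\rho\,\cdot)$ with $\rho$ a density matrix. The
minimum exists by weak* compactness. Note that $\Delta$ bounds the total
variation distance in every experiment, however many results it has. My
main result is that {\it there is a universal constant $K$ such that, in
both cases, every probability assignment satisfies}
\begin{equation}
\epsilon/2\le\Delta\le K\epsilon .
\label{main}
\end{equation}
{\it In the general case one can take $K=6\times10^4$.} The conclusion
used in Ref.~\cite{Simon} is the special case $\epsilon=0$.

The lower bound is the triangle inequality. For the upper bound, call a
function $f:\E\to\mathbb{R}$ $\delta$-additive if
\begin{equation}
|f(E+E')-f(E)-f(E')|\le\delta
\end{equation}
whenever $E,E'\in\E$ and $E+E'\le1$. I will show that {\it for every
bounded $\delta$-additive $f$ there is a bounded Hermitian linear
functional $\varphi$ on $\M$ with}
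\begin{equation}
\sup_{E\in\E}|f(E)-\varphi(E)|\le C\delta ,
\label{stable}
\end{equation}
{\it where $C$ is universal, and $C=C_0=12281$ suffices in the general
case.} For projections in a commutative algebra this is the
Kalton--Roberts theorem.

To see that Eq.~(\ref{stable}) implies Eq.~(\ref{main}), let $f(E)$ be
the midpoint between the infimum and the supremum of the probabilities
of all events with operator $E$. Each of these probabilities is within
$\epsilon/2$ of $f(E)$. Thus $0\le f\le1$, $f(1)=1$, and $f$ is
$\delta$-additive with $\delta=3\epsilon/2$. Put $\kappa=C\delta$. We
may assume $\kappa<1$, since $\Delta\le1$. In the Jordan decomposition
$\varphi=\varphi_+-\varphi_-$, the norm $\|\varphi_\pm\|$ is the
supremum of $\pm\varphi$ over effects, or equivalently over projections.
Hence $\|\varphi_-\|\le\kappa$ and
$1-\kappa\le\|\varphi_+\|\le1+\kappa$. The state
$\omega=\varphi_+/\|\varphi_+\|$ therefore differs from $\varphi$ by at
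most $2\kappa$ on every effect, and
\begin{equation}
\Delta\le3\kappa+\epsilon/2=(9C+1)\epsilon/2 .
\end{equation}
For $C=C_0$ the coefficient of $\epsilon$ is $55265$.

Let me now prove Eq.~(\ref{stable}). The difficulty is that expanding an
operator in a basis takes $d^2$ terms, each of which can contribute an
error. There are three steps. First, operators that sum to zero are
split into a fixed number of bounded pieces each, in such a way that the
pieces cancel in pairs. Second, this cancellation settles the general
case. Third, the ideal case is reduced to the general one.

The first step uses an expander graph. Expanding graphs also underlie
the proof in Ref.~\cite{KR}, where they serve to recombine subsets. By
Friedman's theorem \cite{Friedman}, the second largest adjacency
eigenvalue of a random simple $16$-regular graph on $n$ vertices is at
most $2\sqrt{15}+o(1)$ with probability tending to one. So for every
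sufficiently large $n$ there is such a graph for which this eigenvalue
is at most $8$. Fix one, and write $\av_v$, $\av_{u,v}$ and
$\av_{u\sim v}$ for the averages over vertices, over all ordered pairs,
and over ordered pairs of neighbors. For vectors $\Phi_v$ in any Hilbert
space, the eigenvalue bound gives
\begin{equation}
\av_{u,v}\|\Phi_u-\Phi_v\|^2\le2\av_{u\sim v}\|\Phi_u-\Phi_v\|^2 .
\label{gap}
\end{equation}
I need a similar inequality for Hermitian normal functionals on $\M$,
which in finite dimension are Hermitian matrices with the trace norm.
Transferring such inequalities from Hilbert space by taking square roots
is a known technique \cite{Ozawa}, which I carry out here with explicit
constants.

In the standard representation of $\M$, each positive normal functional
$g$ is the expectation value in a vector $\xi(g)$, and these vectors
obey the Powers--St{\o}rmer inequality
$\|\xi(g)-\xi(h)\|^2\le\|g-h\|$ \cite{PS}. For matrices, $\xi(g)$ is the
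square root, with the Hilbert--Schmidt norm. For Hermitian
$g=g_+-g_-$ put $\Phi(g)=\xi(g_+)\oplus\xi(g_-)$. Then
$\|\Phi(g)\|^2=\|g\|$, and $g(x)$ is the expectation value of
$x\oplus(-x)$ in $\Phi(g)$, so that
\begin{equation}
\|g-h\|\le\|\Phi(g)-\Phi(h)\|\,\|\Phi(g)+\Phi(h)\| .
\label{lower}
\end{equation}
A bound in the other direction follows from the continuity of
$|g|=g_++g_-$ (cf.\ Ref.~\cite{Kosaki}). Let $s=2P-1$, where $P$ is the
support of $g_+$. Then $s^2=1$, $|g|(x)=g(sx)$ and $g(s)=\|g\|$. Define
$t$ in the same way for $h$. We have
\begin{equation}
|g|(x)-|h|(x)=(g-h)(sx)+|h|\big((ts-1)x\big) .
\end{equation}
For $\|x\|\le1$ the Cauchy--Schwarz inequality bounds the squared
modulus of the last term by
\begin{align}
\|h\|\,|h|(2-ts-st)&=2\|h\|\big(\|h\|-h(s)\big)\nonumber\\
&\le4\|h\|\,\|g-h\| ,
\end{align}
where I used $\|h\|-h(s)=\|h\|-\|g\|+(g-h)(s)$. Since
$g_\pm=(|g|\pm g)/2$, the Powers--St{\o}rmer inequality now gives
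\begin{align}
\|\Phi(g)-\Phi(h)\|^2&\le\|g-h\|+\big\||g|-|h|\big\|\nonumber\\
&\le2\|g-h\|+2\sqrt{\|h\|\,\|g-h\|} .
\label{upper}
\end{align}

Place a Hermitian normal functional $g_v$ at each vertex, with
$\sum_vg_v=0$, and define
\begin{gather}
a=\av_v\|g_v\|,\qquad b=\av_{u\sim v}\|g_u-g_v\|,\nonumber\\
\sigma=\av_{u,v}\|\Phi(g_u)-\Phi(g_v)\|^2 .
\end{gather}
Eqs.~(\ref{gap}) and (\ref{upper}), with Cauchy--Schwarz, give
$\sigma\le4b+4\sqrt{ab}$. Because the $g_v$ have mean zero,
$a\le\av_{u,v}\|g_u-g_v\|$. Eq.~(\ref{lower}), Cauchy--Schwarz and the
parallelogram law then give $a^2\le\sigma(4a-\sigma)$. If $b<a/256$, we
would have $\sigma<17a/64$ and hence $a^2<\frac{4063}{4096}a^2$, which
is impossible. Therefore
\begin{equation}
a\le256\,b .
\label{poincare}
\end{equation}

The desired splitting is the dual of this inequality. Let $\B$ be the
set of Hermitian operators in $\M$ with norm at most one. I claim that
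{\it if $x_v\in\B$ and $\sum_vx_v=0$, then there are operators
$y_{vu}\in\B$, one for each ordered pair of neighbors, such that}
\begin{equation}
\frac{x_v}{512}=\frac1{16}\sum_{u:\,u\sim v}y_{vu},\qquad
y_{uv}=-y_{vu} .
\label{flow}
\end{equation}
Indeed, the families $(z_v)$ that can appear on the right-hand side form
a convex, weak* compact set. If $(x_v/512)$ were outside it, some
functional $\av_vg_v(z_v)$, with Hermitian normal $g_v$, would be larger
at $(x_v/512)$ than anywhere on the set. All the families involved sum
to zero, so we may subtract the mean from the $g_v$. On the set the
functional equals $\frac12\av_{u\sim v}(g_v-g_u)(y_{vu})$. Its maximum
is $b/2$, since each edge can be optimized separately. At $(x_v/512)$ it
is at most $a/512$, which by Eq.~(\ref{poincare}) is at most $b/2$. This
contradiction proves the claim.

For the second step, let $F:\B\to\mathbb{R}$ be a bounded odd function
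such that
\begin{equation}
\Big|F\Big(\frac{x+y}2\Big)-\frac{F(x)+F(y)}2\Big|\le J
\label{jensen}
\end{equation}
for all $x,y\in\B$. Iterating four times shows that the corresponding
error for an average of $16$ operators is at most $4J$. Setting $y=0$
and iterating nine times gives
$|F(x)-512F(x/512)|\le(2+4+\dots+512)J=1022J$. Thus Eq.~(\ref{flow})
implies
\begin{equation}
\Big|F(x_v)-32\sum_{u:\,u\sim v}F(y_{vu})\Big|\le c ,
\end{equation}
with $c=(1022+4\cdot512)J=3070J$. When we sum over $v$, the terms
$F(y_{vu})$ and $F(y_{uv})$ cancel, which leaves
$|\sum_vF(x_v)|\le cn$. This holds for every sufficiently long list of
$n$ elements of $\B$ with sum zero.

Suppose now that a finite sum $\sum_iw_ix_i$ vanishes, with $w_i\ge0$
and $x_i\in\B$. Form the list that contains, for each $i$,
$\lfloor Nw_i\rfloor$ copies of $x_i$ and one copy of
$(Nw_i-\lfloor Nw_i\rfloor)x_i$. Its sum is zero. Dividing the preceding
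bound by $N$ and letting $N\to\infty$ yields
\begin{equation}
\Big|\sum_iw_iF(x_i)\Big|\le c\sum_iw_i .
\label{weights}
\end{equation}
A standard argument turns this into a linear approximation. For
Hermitian $x$ define
\begin{equation}
q(x)=\inf\Big\{\sum_iw_i\big(F(x_i)+c\big):\ x=\sum_iw_ix_i\Big\} ,
\end{equation}
with $w_i$ and $x_i$ as before. Eq.~(\ref{weights}) gives $q(0)=0$. It
also shows that $q(x)>-\infty$, as one sees by appending a fixed
decomposition of $-x$. The function $q$ is subadditive and positively
homogeneous, so by the Hahn--Banach theorem there is a real linear
functional $\varphi\le q$. On $\B$ we have $\varphi\le F+c$, and both
$\varphi$ and $F$ are odd. Hence $|F-\varphi|\le c$ on $\B$. In
particular $\varphi$ is bounded, and it extends to a Hermitian
functional on $\M$.

Let $f$ be bounded and $\delta$-additive on all effects. Then $f(E/2)$
is within $\delta/2$ of $f(E)/2$, and so $f((E+E')/2)$ is within
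$2\delta$ of $(f(E)+f(E'))/2$ for any two effects. The odd function
\begin{equation}
F(x)=f\Big(\frac{1+x}2\Big)-f\Big(\frac{1-x}2\Big)
\end{equation}
therefore satisfies Eq.~(\ref{jensen}) with $J=4\delta$, and is within
$c=12280\,\delta$ of some $\varphi$. The quantity
\begin{equation}
F(2E-1)+F(1)=f(E)-f(1-E)+f(1)-f(0)
\end{equation}
is within $2\delta$ of $2f(E)$ and within $2c$ of $2\varphi(E)$. Thus
$|f(E)-\varphi(E)|\le C_0\delta$, which is Eq.~(\ref{stable}) in the
general case.

The third step uses the Bunce--Wright form of Gleason's theorem
\cite{BW}. It states that, on a von Neumann algebra without a type
$\mathrm{I}_2$ summand, every bounded function of projections that is
additive on orthogonal pairs extends to a bounded linear functional.
Neither positivity nor countable additivity is required. This makes it
possible to apply the theorem to an entire sequence of hypothetical
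counterexamples at once.

Suppose that no universal $C$ exists in the ideal case. Then there are
algebras $\M_n$ without type $\mathrm{I}_2$ summands, and bounded
$\delta_n$-additive functions $f_n$ on their projections, whose uniform
distance from the bounded Hermitian functionals exceeds $n\delta_n$. A
best approximation exists by weak* compactness. After subtracting it and
rescaling, we may assume that $|f_n|\le1$, that the distance equals $1$,
and that $\delta_n<1/n$.

Let $\beta_k(\lambda)$ be the $k$th binary digit of $\lambda\in[0,1]$,
using the non-terminating expansion for $\lambda>0$. For any effect $E$
the operators $\beta_k(E)$ are projections in the same algebra, and
$E=\sum_{k\ge1}2^{-k}\beta_k(E)$. Define
\begin{equation}
\hat f_n(E)=\sum_{k\ge1}2^{-k}f_n\big(\beta_k(E)\big) .
\end{equation}
This extends $f_n$, because $\beta_k(P)=P$ for a projection $P$. If
$\hat f_n$ were $1/(2C_0)$-additive on effects, the second step would
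put $f_n$ within $1/2$ of a bounded Hermitian functional. So there are
effects $G_n,G_n'\in\M_n$ with $G_n+G_n'\le1$ and
\begin{equation}
|\hat f_n(G_n+G_n')-\hat f_n(G_n)-\hat f_n(G_n')|>\frac1{2C_0} .
\label{defect}
\end{equation}
The bounded sequences $(x_n)$ with $x_n\in\M_n$ form a von Neumann
algebra, again without a type $\mathrm{I}_2$ summand. On its projections
define
\begin{equation}
\mu\big((P_n)\big)=\lim_{\mathcal U}f_n(P_n) ,
\end{equation}
where the limit is taken along a free ultrafilter $\mathcal U$ on the
positive integers. The function $\mu$ is bounded, and it is {\it
exactly} additive since $\delta_n\to0$. It therefore extends to a
bounded linear functional, which I also call $\mu$. The binary series
converge uniformly in $n$, so for every sequence of effects $H_n\in\M_n$,
\begin{equation}
\lim_{\mathcal U}\hat f_n(H_n)
=\sum_k2^{-k}\mu\big((\beta_k(H_n))\big)=\mu\big((H_n)\big) .
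\end{equation}
By the linearity of $\mu$, the left-hand side of Eq.~(\ref{defect})
tends to zero along $\mathcal U$. This contradiction completes the proof
of Eqs.~(\ref{stable}) and (\ref{main}).

It is worth noting that independence of the dimension is a special
property of the set of effects. On the set of density matrices, the
normalized entropy $S(\rho)/\log_2d$ (with $S$ in bits) satisfies
Eq.~(\ref{jensen}) with $J=1/\log_2d$. Yet it is at distance at least
$1/2$ from every affine function, since it vanishes on pure states and
equals one on their uniform mixture. This is essentially the
counterexample of Ref.~\cite{Ribe}. Small errors do add up in that
setting, and it is Eq.~(\ref{flow}) that prevents them from doing so for
measurements.

Eq.~(\ref{main}), like Gleason's theorem, provides some state. Is it the
state that was prepared? Suppose that $d$ is finite and that some event
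with operator $|\psi\rangle\langle\psi|$ has probability at least
$1-\eta$. For a system prepared in $|\psi\rangle$ one expects $\eta=0$,
since an ideal measurement in a basis containing $|\psi\rangle$ produces
only one experience. The optimal $\rho$ then obeys
$\langle\psi|\rho|\psi\rangle\ge1-\eta-K\epsilon$, so its trace distance
from $|\psi\rangle\langle\psi|$ is at most $\sqrt{\eta+K\epsilon}$
\cite{FvdG}. Consequently
\begin{equation}
|p_X(A)-\langle\psi|E_X(A)|\psi\rangle|
\le K\epsilon+\sqrt{\eta+K\epsilon}
\label{pure}
\end{equation}
for all events. The square root is unavoidable, even if results of zero
amplitude never occur. Take $|\chi\rangle$ orthogonal to $|\psi\rangle$
and $0<\tau<1$. In each basis, start from the Born weights of
$\sqrt{1-\tau}\,|\psi\rangle+\sqrt\tau\,|\chi\rangle$, delete the
results orthogonal to $|\psi\rangle$, and renormalize. The deleted
weight is at most $\tau$, so no event changes its probability by more
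than $\tau$. Thus $\epsilon\le2\tau$ and $\eta=0$. But the two vectors
are at trace distance $\sqrt\tau$, so the left-hand side of
Eq.~(\ref{pure}) is at least $\sqrt\tau-\tau$ for some event.

It is also essential that Eq.~(\ref{eps}) refers to events, whereas
exact non-contextuality can be phrased for single basis vectors, as in
Ref.~\cite{Simon}. Consider the law that assigns to a basis
$\{|i\rangle\}$ the probabilities
\begin{equation}
p(i)=|\langle i|\psi\rangle|^4
+\frac1d\Big(1-\sum_j|\langle j|\psi\rangle|^4\Big) .
\end{equation}
The probability of any one vector varies by at most $1/d$ between bases.
However, $|\psi\rangle$ has probability one, while the two vectors
$(|\psi\rangle\pm|\chi\rangle)/\sqrt2$, whose span contains
$|\psi\rangle$, together have probability $1/2+1/d$. Hence
$\Delta\ge1/4-1/(2d)$.

Why should $\epsilon$ be small? The last example is compatible with
unitary dynamics and with orthogonal experiences, so some further input
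is needed. One familiar candidate is the absence of signaling
\cite{nosig}, and Eq.~(\ref{main}) makes it quantitative. Suppose that
$3\le d<\infty$, and that probabilities are assigned to bases regardless
of how the ideal measurement is realized. Alice records a projection $P$
through the interaction
\begin{equation}
|S\rangle|O_0\rangle\to
P|S\rangle|O_{\rm yes}\rangle+(1-P)|S\rangle|O_{\rm no}\rangle
\end{equation}
and sends the system to Bob, who is far away. He measures it in a basis
of his choice in which $P$ is diagonal. Together they have performed an
ideal measurement in that basis, and Alice's ``yes'' is its event with
operator $P$. So $\epsilon$ is exactly the supremum of the shifts that
Bob's choice can cause in her probability. Any such law at distance
$\Delta$ from the Born rule thus allows shifts approaching at least
$\Delta/K$, with a single system and whatever its dimension. In contrast
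to Ref.~\cite{BBJ}, nothing is assumed about the functional form of the
law.

I have shown that the route from an observer's experiences to the Born
rule does not depend on exact non-contextuality, or on exact
orthogonality. Small contextuality is necessary and sufficient for the
rule to hold approximately, uniformly in the size of the system. The
result does not explain why an observer should use probabilities in the
first place. It also leaves the best value of $K$ open. I have not tried
to optimize the explicit constant, and for ideal measurements the proof
gives a universal constant without a numerical value. But it does imply
that any substantial departure from the Born rule must already be
visible in the probability of one event, compared between just two
experiments.

\end{document}
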